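# Suslin's cancellation conjecture for arbitrary affine varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that projective modules of rank $d-1$ over a $d$-dimensional affine algebra over an algebraically closed field are cancellative. There is no restriction on the singularities or on the characteristic. In the same generality we prove Murthy's conjecture that such a module has a free summand when its top Chern class vanishes.

The proof replaces the variety by its henselisation inside a smooth one, and shows that this regular scheme has cohomological dimension at most $d$ for the sheaves of $\mathbb A^1$-obstruction theory. The obstructions at the characteristic are removed by trace methods, following the approach of Elmanto and Morrow to the motivic cohomology of singular schemes.

## 1. Introduction

The cancellation problem for projective modules goes back to Serre and Bass. A finitely generated projective module $P$ over a ring $A$ is *cancellative* if $P\oplus A^n\cong Q\oplus A^n$ always implies $P\cong Q$. For $A$ Noetherian of dimension $d$, Bass proved this whenever $P$ has rank $>d$. Suslin [Su1] showed that rank $d$ suffices when $A$ is of finite type over an algebraically closed field, and asked how far this bound could be lowered [Su3]. Mohan Kumar [MK] then found non-free, stably free modules of rank $d-2$ whenever $d-2$ is prime. The assertion that cancellation holds in the remaining rank $d-1$ is known as Suslin's cancellation conjecture.

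A parallel question concerns free summands. On a smooth affine $d$-fold over an algebraically closed field, Murthy [Mu] showed that a bundle of rank $d$ splits off a trivial line bundle exactly when its top Chern class vanishes. The same statement in rank $d-1$ is known as Murthy's splitting conjecture.

In this article we prove both conjectures for all affine varieties. Throughout, $k$ is an algebraically closed field of any characteristic.

**Theorem 1.1.** *Let $d\ge2$, let $A$ be a finitely generated $k$-algebra of dimension $\le d$, and let $P$ be a projective $A$-module of rank $d-1$.*

1. *Cancellation: $P$ is cancellative. In particular, stably free $A$-modules of rank $d-1$ are free.*
2. *Splitting: $P$ has a free summand of rank one if and only if it is the pullback of a bundle $\mathcal P$, on some smooth affine $k$-variety $U$, such that $c_{d-1}(\mathcal P)=0$ in $\mathrm{CH}^{d-1}(U)$. For smooth $A$ this condition just says that $c_{d-1}(P)=0$.*
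3. *Threefolds: if $d=3$, then $P$ is determined up to isomorphism by $\det P$ and by its Chern class $c_2(P)\in H^4_{\rm mot}(A,\mathbb Z(2))$ in the motivic cohomology of* [EM].

Apart from results special to $k=\overline{\mathbb F}_p$, the strongest earlier theorems known to us are the following. Fasel–Rao–Swan [FRS] proved (1) for stably free modules, assuming that $(d-1)!\in k^\times$ and that $A$ is normal (smooth if $d=3$). Fasel [Fa], building on work of Du [Du], proved (1) for smooth $A$ when $d!\in k^\times$. For smooth $A$ in characteristic $\neq2$, Asok–Fasel [AF1, AF2] proved (3), and (2) for $d\le4$. Asok–Bachmann–Hopkins [ABH] proved (2) for smooth $A$ in characteristic zero, using their motivic Freudenthal theorem. Our proof does not use these results.

### 1.1. Smooth tubes around singular varieties

Obstruction theory for vector bundles via $\mathbb A^1$-homotopy requires regularity. Elmanto and Morrow [EM, §3.2, §7] study a singular ring by mapping an ind-smooth algebra onto it with henselian kernel, and we do the same. Embed $X=\operatorname{Spec}A$ in a smooth affine variety, and let $Y$ be the henselisation along $X$. We call $Y$ a *tube*. It is regular and has the same vector bundles as $X$. Its Krull dimension can be arbitrarily large, but its top cohomology groups behave like those of a smooth affine $d$-fold.

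**Theorem 1.2** (See Theorems 4.1 and 5.1). *Let $Y$ be a tube around an affine variety of dimension $\le d$, let $L$ be a line bundle on $Y$, and let $F$ be a strictly $\mathbb A^1$-invariant sheaf with $\mathbb G_m$-action.*

1. *$H^i(Y,F(L))=0$ for $i>d$.*
2. *If $d\ge2$ and $F$ is torsion, then $H^d(Y,F(L))=0$.*
3. *If $d\geq3$, then $H^{d-1}(Y,K_d^{MW}(L))$ is divisible and $\mathrm{CH}^d(Y)$ is uniquely divisible.*

Because of (2), we only need rational information about the second non-zero homotopy sheaf of $\mathbb A^n\setminus0$. That information comes from Suslin's matrices.

### 1.2. Divisibility via trace methods

The central idea of [EM] is to control motivic cohomology through the trace map $\mathrm K\to\mathrm{TC}$, whose target is built from differential forms and whose fibre behaves like a topological invariant. Information passes from $K$-theory to individual cohomology groups when a spectral sequence has too few columns to carry differentials, as in [EM, §5.2].

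This is how we prove Theorem 1.2(3) at the characteristic $p$. We first reduce to tubes around threefolds. There, parts (1) and (2) force the descent spectral sequence for the fibre of the trace map modulo $p$ into a single column. Rigidity then lets us compute that fibre on the singular threefold itself, where it vanishes in the relevant degrees. The absence of torsion in $\mathrm{CH}^d(Y)$ comes from the fibre sequences of [EM] for motivic cohomology with finite coefficients.

### 1.3. Other related work

Playing a divisible group against the factorial in Suslin's matrices is the method of [Su1], developed further in [FRS, Du, Fa]. The use of smooth curves avoiding the singular locus is also classical [Su1, Mu]. The rational splitting behind Lemma 3.4 is due to Asok–Fasel–Hopkins [AFH].

Our moving lemma adapts Chow's projection method. Versions for cohomology with supports are due to Levine [Le] and Schreieder [Schr]; we need in addition twisted coefficients and transversality. Chern classes on singular varieties were defined by pullback from smooth ones by Fulton [Fu1]. In rank $d$, an obstruction theory for singular rings was given by Schlichting [Schl]. Torsion-freeness of the Levine–Weibel group of zero cycles on an affine variety is a theorem of Krishna [Kr], of which Theorem 5.1(2) is a variant for tubes.

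### 1.4. Outline of the paper

After fixing conventions in §2, we collect the inputs from $\mathbb A^1$-homotopy theory and trace methods in §3. The moving lemma and the vanishing theorems are proved in §4, and the divisibility theorems in §5. Theorem 1.1 is deduced in §6.

## 2. Some notation and conventions

A *variety* is a separated $k$-scheme of finite type, and smooth varieties are taken to be equidimensional. Sheaves and cohomology refer to the Nisnevich topology unless stated otherwise.

### 2.1. Tubes

A *tube* is the henselisation $Y$ of a smooth affine variety $V$ along a closed subscheme $X$, called its *core*. It is a *$d$-tube* if $\dim X\le d$. The scheme $Y$ is affine, regular and Noetherian, and depends only on $X_{\rm red}$.

It is the limit of the affine étale neighbourhoods of $X$ in $V$, and to *shrink* $V$ means to replace it by one of these. The value on $Y$ of an invariant of smooth varieties is the corresponding filtered colimit. Bundles and cohomology classes on $Y$ are tacitly defined over $V$, after shrinking. We use four standard facts.

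- **(T1)** Restriction from $Y$ to $X$ is bijective on isomorphism classes of vector bundles.
- **(T2)** If $T\subseteq Y$ is a closed subscheme containing $X_{\rm red}$, then every morphism from $T$ to a smooth affine variety extends to $Y$ [El].
- **(T3)** $Y$ and $X$ have the same étale cohomology with finite coefficients [Ga].
- **(T4)** If $V'\subseteq V$ is closed, and smooth of pure dimension along $X$, then $V'\times_VY$ is a tube with core $V'\cap X$. It is empty if $V'\cap X$ is.

### 2.2. General sections

A *general* element of a $k$-vector space is one lying in a dense open subset of a sufficiently large finite-dimensional subspace.

**Lemma 2.1** (Bertini). *Let $s$ be a section of a vector bundle $E$ on a smooth affine variety $V$, and let $J\subseteq\mathcal O(V)$ be an ideal. Let $T\subseteq V$ be smooth, locally closed and disjoint from the zero locus of $J$. Let $Z$ be a locally closed subscheme of codimension $c$ in the total space of $E$, smooth over $V$. Then, for general $\gamma\in J\cdot H^0(V,E)$, the restriction of $s+\gamma$ to $T$ is transverse to $Z$. In particular it misses $Z$ if $c>\dim T$.*

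*Proof.* A large enough subspace $\Gamma$ surjects onto the $1$-jets of $E$ at each closed point $t\in T$. Meeting $Z$ at $t$ imposes $c$ conditions on $\gamma$. If $c\le\dim T$, failure of transversality imposes $\dim T-c+1$ more. The bad pairs $(t,\gamma)$ therefore form a set of dimension $<\dim\Gamma$. ∎

## 3. Recollections of homotopy sheaves and trace methods

### 3.1. Cohomology with twisted coefficients

A *coefficient sheaf* is a strictly $\mathbb A^1$-invariant sheaf of abelian groups $F$ on smooth varieties, together with an action of $\mathbb G_m$. Kernels, cokernels and filtered colimits of coefficient sheaves are again coefficient sheaves, and the contraction $F_{-1}=\ker(F(-\times\mathbb G_m)\xrightarrow{1^*}F)$ is exact [Mo]. For a line bundle $L$ on a smooth variety $V$, let $F(L)$ be the twist of $F$ by $L$.

We need the following properties [Mo, Ch. 5], [CHK]. The twisted statements reduce to the untwisted ones by working locally or semilocally on $V$.

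- **(H1)** The groups $H^i_W(V,F(L))$, for closed $W\subseteq V$, satisfy homotopy invariance and étale excision.
- **(H2)** If $V'\subseteq V$ is smooth and closed of codimension $c$, with trivialised normal bundle, then $H^i_{V'}(V,F(L))\cong H^{i-c}(V',F_{-c}(L))$. This comes from deformation to the normal cone, so it is natural for étale maps and for homomorphisms of sheaves defined over $V$.
- **(H3)** $H^*(V,F(L))$ is computed by the Cousin complex, whose $i$-th term is isomorphic to $\bigoplus_{v\in V^{(i)}}F_{-i}(k(v))$. If $\operatorname{codim}W\ge i$, then $H^i_W(V,F(L))$ is the group of $i$-cocycles supported on $W$. For quasi-projective $V$, the complex becomes exact in positive degrees after semilocalising at finitely many points.

### 3.2. Milnor–Witt $K$-theory

A unit $u$ acts on $K_n^{MW}$ by $\langle u\rangle=1+\eta[u]$, and so acts trivially on $K_n^M=K_n^{MW}/\eta$. For $n\ge1$ we have [Mo, Ch. 3]
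$$\underline{\mathrm{Hom}}(K_n^{MW},F)=F_{-n},\qquad (K_n^{MW})_{-1}=K_{n-1}^{MW}.\tag{3.1}$$
As $-1$ is a square in $k$, we also have $[u^m]=m[u]$ and $2\eta=0$.

**Lemma 3.1.** *If $mF=0$ and $L$ is an $m$-th power, then $F(L)\cong F$.*

*Proof.* Let $a\in F(U)$. By (3.1) there is a homomorphism $\phi:K_1^{MW}\to F$ over $U$ such that $u\cdot a-a=\phi([u])$ for all units $u$. Hence $u^m\cdot a-a=m\phi([u])=0$, so $m$-th powers act trivially. ∎

**Lemma 3.2.** *Let $Y$ be a tube, $\ell$ a prime and $a,n\ge1$. Suppose that $H^a(Y,K_j^M/\ell)=0$ for all $j\ge n$, and that $H^{a+1}(Y,-)$ vanishes on all twists of torsion coefficient sheaves. Then $H^a(Y,K_n^{MW}(L))$ is $\ell$-divisible for every $L$.*

*Proof.* Filter $K=K_n^{MW}$ by the images of $\eta^i:K^{MW}_{n+i}\to K$. Over a field the $i$-th step is $I^iK$, where $I$ is the fundamental ideal. By the Tsen–Lang theorem, $i$-fold Pfister forms are isotropic, hence metabolic, over fields of transcendence degree $<i$. So the filtration is finite on $Y$.

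The graded pieces of the induced filtration on $K/\ell$ have trivial $\mathbb G_m$-action. They are quotients of the sheaves $K^M_{n+i}/\ell$ by torsion coefficient sheaves, so their $H^a$ vanishes. Thus $H^a(Y,(K/\ell)(L))=0$. Since also $H^{a+1}(Y,K[\ell](L))=0$, multiplication by $\ell$ is surjective on $H^a(Y,K(L))$. ∎

### 3.3. Vector bundles and Suslin matrices

Let $B_n$ and $S_n$ be the motivic localisations of $B\mathrm{GL}_n$ and $\mathbb A^n\setminus0$. We write $\pi_i(S_n)$ and $\pi_i(\mathrm{GL}_n)$ for $\mathbb A^1$-homotopy sheaves.

**Theorem 3.3** ([Mo], [AHW]).

1. *For $V$ smooth and affine, $\pi_0(B_n(V))$ is the set of isomorphism classes of bundles of rank $n$. For each such bundle $E$, the map $\mathrm{Aut}(E)\to\pi_1(B_n(V),E)$ is surjective.*
2. *For $n\ge2$ there is an $\mathbb A^1$-fibre sequence $\mathrm{GL}_n\xrightarrow{q}S_n\to B_{n-1}\to B_n$. The space $S_n\simeq S^{n-1}\wedge\mathbb G_m^{\wedge n}$ is $(n-2)$-connected, and $\pi_{n-1}(S_n)=K_n^{MW}$.*
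3. *For $i\geq1$ and $n\ge i+2$, the sheaf $\pi_i(\mathrm{GL}_n)$ is the Quillen $K$-sheaf $K_{i+1}$.*

Both parts of (1) follow from the description in [AHW, §5] of $B_n(V)$ as the realisation of the groupoids of bundles on $V\times\Delta^\bullet$, whose sets of components are constant.

Let $E$ be a bundle of rank $n\geq 2$ on $V$, with determinant $L$. Let $\mathcal S_E$ be the fibre of $B_{n-1}\to B_n$ over $E$, and let $\mathcal G_E$ be the loop space of $B_n$ at $E$. These are $\mathbb A^1$-invariant sheaves of spaces over $V$, and $\mathcal G_E$ acts on $\mathcal S_E$. They are the twists by $E$ of $S_n$ and of the localisation of $\mathrm{GL}_n$. Elementary matrices act trivially on homotopy sheaves, so for $i\ge1$
$$\pi_i\mathcal S_E=\pi_i(S_n)(L),\qquad\pi_i\mathcal G_E=\pi_i(\mathrm{GL}_n)(L).$$
No base point is needed, since $S_n$ is simply connected for $n\ge3$ and $S_2\simeq\mathrm{SL}_2$. For affine $V$, Theorem 3.3(1) shows that every element of $\pi_0\mathcal S_E(V)$ comes from a nowhere vanishing section of $E$.

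**Lemma 3.4** (cf. [AFH, §5]). *Let $n\ge2$.*

1. *The cokernel of $q:\pi_i(\mathrm{GL}_n)\to\pi_i(S_n)$ is torsion for all $i\ge1$.*
2. *The sheaves $\pi_{n-1}(\mathrm{GL}_n)_{-n-1}$ and $\pi_n(S_n)_{-n-1}$ are torsion.*
3. *There is a $\mathbb G_m$-equivariant map $\sigma:K_n^{MW}\to\pi_{n-1}(\mathrm{GL}_n)$ such that $q\sigma$ is multiplication by a non-zero integer.*

*Proof.* (1): Over the quadric $\sum x_iy_i=1$, which is $\mathbb A^1$-equivalent to $S_n$, the column $(x_1^{(n-1)!},x_2,\dots,x_n)$ can be completed to an invertible matrix [Su2]. This gives a map $\alpha:S_n\to\mathrm{GL}_n$, which we may take to be pointed, such that $q\alpha$ has degree $(n-1)!$. For $n=2$ it is a section of $q$.

For $n\ge3$, Theorem 3.3(2) shows that $q\alpha$ is induced by a self-map of $S^{n-1}$ of degree $(n-1)!$. Motivic localisation preserves rational equivalences of simply connected sheaves [AFH, §4]. So $q\alpha$ acts invertibly on $\pi_i(S_n)\otimes\mathbb Q$.

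(2): By (1) there are exact sequences
$$0\to\pi_i(\mathrm{GL}_{r-1})_{\mathbb Q}\to\pi_i(\mathrm{GL}_r)_{\mathbb Q}\to\pi_i(S_r)_{\mathbb Q}\to0\qquad(r\ge2).$$
Thus the sheaves $\pi_i(\mathrm{GL}_r)_{\mathbb Q}$ filter $(K_{i+1})_{\mathbb Q}$, with graded pieces $\pi_i(S_r)_{\mathbb Q}$. The first claim follows because $(K_n)_{-n-1}=0$.

For the second, take $i=n$ and contract $n+1$ times. We obtain a filtration of the constant sheaf $\mathbb Q$. The graded piece with $r=n+1$ is $K_0^{MW}\otimes\mathbb Q$, which has non-zero stalks. So the piece with $r=n$ vanishes.

(3): Write $\pi=\pi_{n-1}(\mathrm{GL}_n)$ and view $\alpha_*:K_n^{MW}\to\pi$ as an element of $\pi_{-n}(k)$. Conjugating it by the universal unit and subtracting $\alpha_*$ gives an element of $\pi_{-n}(\mathbb G_m)$ vanishing at $1$, that is, an element of $\pi_{-n-1}(k)$. This is torsion by (2). Hence a non-zero multiple of $\alpha_*$ is equivariant. ∎

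### 3.4. The trace map and motivic cohomology of singular schemes

If $k$ has characteristic $p>0$, put
$$\tilde\nu(j)(R)=\operatorname{coker}\big(C^{-1}-1:\Omega^j_R\to\Omega^j_R/d\Omega^{j-1}_R\big).$$
Let $\mathrm K^{\inf}$ be the fibre of the trace map from non-connective $K$-theory to $\mathrm{TC}$.

**Theorem 3.5** ([GL], [GH], [CMM]). *In characteristic $p$, the functor $\mathrm K^{\inf}/p$ is a Nisnevich sheaf commuting with filtered colimits of rings.*

1. *On a regular Noetherian $k$-scheme, its $n$-th homotopy sheaf is the sheafification of $\tilde\nu(n+2)$.*
2. *A surjection with henselian kernel induces isomorphisms on $\tilde\nu(j)$ for all $j$, and on $\pi_n(\mathrm K^{\inf}/p)$ for $n\ge1$.*

The rigidity theorem of [CMM] concerns connective $K$-theory. Passing to the non-connective theory does not change $\pi_n(\mathrm K^{\inf}/p)$ for $n\ge1$.

**Theorem 3.6** ([EM]). *There are natural complexes $\mathbb Z(j)^{\rm mot}$ on quasi-compact, quasi-separated $k$-schemes. They commute with filtered colimits of rings, satisfy the projective bundle formula, and give the usual motivic cohomology on smooth varieties. For $X$ Noetherian of finite dimension they have the following properties.*

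1. *There is a natural convergent spectral sequence $H^{i-j}_{\rm mot}(X,\mathbb Z(-j))\Rightarrow\mathrm K_{-i-j}(X)$. It degenerates rationally, giving the decomposition into Adams eigenspaces.*
2. *$H^i_{\rm mot}(X,\mathbb Z(j))=0$ for $i>j+\dim X$.*
3. *For $\ell$ invertible in $k$, respectively for $p=\operatorname{char}k$, there are fibre sequences*
$$\mathbb Z(j)^{\rm mot}(X)/\ell\to R\Gamma_{\text{ét}}(X,\mu_\ell^{\otimes j})\to\big(L_{\rm cdh}\tau^{>j}R\Gamma_{\text{ét}}(-,\mu_\ell^{\otimes j})\big)(X),$$
$$\mathbb Z(j)^{\rm mot}(X)/p\to\mathbb F_p(j)^{\rm syn}(X)\to R\Gamma_{\rm cdh}(X,\tilde\nu(j))[-j-1].$$
*For affine $X$, the syntomic term lies in degrees $\le j+1$.*

We write $\mathrm{Fil}^\star\mathrm K_0$ for the filtration given by (1). On smooth varieties it is the filtration by codimension of support.

The next lemma is known [AB], and we recall its proof.

**Lemma 3.7.** *If $k$ has characteristic $p$ and $\kappa/k$ is finitely generated of transcendence degree $\le j$, then $\tilde\nu(j)(\kappa)=0$.*

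*Proof.* We may assume that $\kappa$ has a $p$-basis $t_1,\dots,t_j$, since otherwise $\Omega^j_\kappa=0$. Put $\omega=\bigwedge_i dt_i/t_i$, and write elements of $\kappa$ as $x=\sum_Ix_I^pt^I$ with $I\in\{0,\dots,p-1\}^j$. Modulo exact forms, $x\omega\equiv x_0^p\omega$ and $(C^{-1}-1)(x\omega)\equiv(x-x_0)^p\omega$.

It is therefore enough to solve $x-x_0=a$ for a given $a\in\kappa$. The form $\sum t^Ix_I^p-x_0z^{p-1}-az^p$ has degree $p$ in $p^j+1$ variables, so it has a non-trivial zero by Tsen–Lang. At this zero $z\ne0$, because the $t_i$ are $p$-independent. ∎

## 4. The cohomological dimension of a tube

The goal of this section is the following vanishing theorem.

**Theorem 4.1.** *Let $Y$ be a $d$-tube, $L$ a line bundle on $Y$, and $F$ a coefficient sheaf.*

1. *$H^i(Y,F(L))=0$ for $i>d$.*
2. *Suppose that $d\ge2$. Then $H^d(Y,F(L))$ is divisible, and it is zero if $F$ is torsion.*

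Throughout the section we take the core $X\subseteq V$ to be reduced.

### 4.1. A moving lemma

Say that a closed subset $W\subseteq V$ of pure codimension $i$ is *transverse* to $X$ if, at every point of $W\cap X$, both are smooth and their tangent spaces are complementary. If $i>\dim X$, this means that $W\cap X=\emptyset$.

**Proposition 4.2** (Moving lemma). *Let $V$ be smooth and affine, let $X\subseteq V$ be reduced and closed, and let $i\ge\max(\dim X,1)$. Every class in $H^i(V,F(L))$ is represented by a cocycle whose support is transverse to $X$.*

*Proof.* Let $c$ be a cocycle with support $W$, and let $\Sigma\subseteq W$ be a finite set of closed points. We will prove:

(†) *$c$ is cohomologous to a cocycle whose support $W'$ misses $\Sigma$ and is transverse to $X$ outside $W$.*

This suffices. Indeed, choose $\Sigma\subseteq W\cap X$ to meet every irreducible component of $W\cap X$. If $\dim(W\cap X)>0$, then $\dim(W'\cap X)<\dim(W\cap X)$. If $W\cap X$ is finite, then $W'\cap W\cap X=\emptyset$, so $W'$ is transverse to $X$.

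**Step 1.** Let $N=\dim V$. As $V$ is affine, there is an immersion $V\subseteq\mathbb P^M$ with $\mathcal O(1)|_V=L$. Let $\overline V$ and $\overline W$ be the closures. For $x\in\Sigma$, the embedded tangent space of $V$ at $x$ and the cone over $\overline W$ with vertex $x$ both have dimension $\le N$. A general linear subspace of codimension $N+1$ misses these and $\overline V$. Projection from it is a finite map $\psi:\overline V\to\mathbb P^N$ which is étale at each $x\in\Sigma$ and satisfies $\psi^{-1}\psi(x)\cap\overline W=\{x\}$.

Hence, over some neighbourhood $U_0$ of $\psi(\Sigma)$, the map $\psi|_{\overline W}$ is a closed immersion and $\overline W$ lies in the étale locus of $\psi|_V$. Put $W_0=W\cap\psi^{-1}(U_0)$. There is an open $V_0\subseteq V$ with $V_0\cap W=W_0$ such that $V_0\to U_0$ is an étale neighbourhood of $\psi(W_0)$. By excision, $c|_{V_0}$ is the pullback of a cocycle $c_0$ on $U_0$ with coefficients in $F(\mathcal O(1))$.

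By (H3) we can write $c_0=\partial b$ near $\psi(\Sigma)$. Regard $b$ as a cochain on $\mathbb P^N$. Let $\tilde c$ be its coboundary there, with support $\tilde W$. After making $U_0$ and $V_0$ smaller, we have on $V_0$
$$\psi^{-1}(\tilde W)=W_0\ \text{ as schemes},\qquad\psi^*\tilde c=c.\tag{4.1}$$

**Step 2.** We now fix $\tilde c$ and perturb $\psi$. On $V$ the map $\psi$ is given by a nowhere vanishing section $s$ of $L^{\oplus(N+1)}$. Let $I$ be the ideal of $W$, and let $\gamma\in I^2H^0(V,L^{\oplus(N+1)})$ be general. Apply Lemma 2.1, taking for $Z$ the zero section and the punctured cones over the strata of a smooth stratification of $\tilde W$, and for $T$ the set $V\setminus W$ and the strata of $X\setminus W$.

We find that $s+\gamma$ vanishes nowhere, so it defines $\psi':V\to\mathbb P^N$ with $\psi'^*\mathcal O(1)=L$. Moreover $\psi'^{-1}(\tilde W)$ has codimension $\ge i$, and it is transverse to $X$ outside $W$. The cocycle $c'=c-\psi'^*\tilde c$ is cohomologous to $c$, because $\tilde c$ is a coboundary. Its support is a union of components of $W\cup\psi'^{-1}(\tilde W)$.

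**Step 3.** It remains to see that $c'$ vanishes near $\Sigma$. The section $s+t\gamma$ defines a map $\Psi:\Omega\to\mathbb P^N$ on a neighbourhood $\Omega$ of $W_0\times\mathbb A^1$ in $V_0\times\mathbb A^1$. Let $J$ be the ideal of $\Psi^{-1}(\tilde W)$. Since $\Psi\equiv\psi$ modulo $I^2$, (4.1) gives $J+I^2=I$ on $\Omega$. By Nakayama's lemma we may shrink $\Omega$ so that $J=I$. Then
$$\Psi^*\tilde c\in H^i_{W_0\times\mathbb A^1}(\Omega,F(L))=H^i_{W_0\times\mathbb A^1}(V_0\times\mathbb A^1,F(L)).$$
Its restrictions to $t=0$ and $t=1$ agree by (H1). So $\psi'^*\tilde c=\psi^*\tilde c=c$ near $W_0$, which proves (†). ∎

*Proof of Theorem 4.1(1).* By the proposition, a class of degree $>d$ is supported on a closed subset missing $X$. Such a subset has empty preimage in $Y$. ∎

### 4.2. The top degree

We first treat tubes around smooth curves.

**Lemma 4.3.** *If the core of $Y$ is a smooth curve $C$ and $F$ is torsion, then $H^1(Y,F(L))=0$.*

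*Proof.* By a filtered colimit we may assume that $mF=0$ for some $m\geq1$. The group $\operatorname{Pic}Y=\operatorname{Pic}C$ is a quotient of the points of a Jacobian, so it is divisible. By Lemma 3.1 we may therefore take $L$ to be trivial.

We claim that $H^1(Y,F)$ is generated by the images of $H^1(Y,K_1^{MW})$ under homomorphisms $K_1^{MW}\to F$ defined over $Y$. By Proposition 4.2, any class is supported on a divisor $W$ transverse to $C$. The scheme $W_Y=W\times_VY$ is a disjoint union of henselian local schemes. Shrinking $V$ and splitting the class into summands, we may assume that $W$ is smooth, has trivial normal bundle, and meets $C$ in a single point $x$. By (H2) the class is then given by some $a\in F_{-1}(W)$.

By transversality, the projection $W_Y\to W$ and the constant map $C\to\{x\}$ glue to a morphism $W_Y\cup C\to W$. Extend it by (T2) to $\rho:Y\to W$. By (3.1), the section $\rho^*a\in F_{-1}(Y)$ is a homomorphism $K_1^{MW}\to F$ over $Y$. It carries the class of $1\in K_0^{MW}(W)$ to our class, by the naturality in (H2). This proves the claim.

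Apply the claim first to $F=K_j^M/\ell$, with $j\ge1$. The homomorphisms in question are multiplication by sections of $K^M_{j-1}/\ell$, so they factor through $\mathbb G_m$. Since $\operatorname{Pic}Y$ is divisible, $H^1(Y,K_j^M/\ell)=0$. Now Lemma 3.2 and Theorem 4.1(1) show that $H^1(Y,K_1^{MW})$ is divisible. Its images in the $m$-torsion group $H^1(Y,F)$ are zero, and the lemma follows from the claim. ∎

*Proof of Theorem 4.1(2).* Suppose that $F$ is torsion, and represent a class of degree $d$ by a cocycle with support $W$ transverse to $X$. Let $X^\circ$ be the open set where $X$ is smooth of dimension $d$, and put $Z=X\setminus X^\circ$. Since $W\cap Z=\emptyset$, some function $f$ vanishes on $W$ and equals $1$ on $Z$.

Let $J$ be the ideal of $W\cup Z$, and let $V'\supseteq W$ be the zero scheme of $(f,0,\dots,0)+\gamma$, for general $\gamma\in J^{\oplus(d-1)}$. As $d\ge2$, it misses $Z$. It meets $X^\circ\setminus W$ transversally by Lemma 2.1. The same holds at the finitely many points of $W\cap X$, where $J$ surjects onto the cotangent space of $X$.

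Thus $Y'=V'\times_VY$ is a tube around a smooth curve. By (H2), our class comes from $H^1(Y',F_{-(d-1)}(L))$, which is zero by Lemma 4.3.

For general $F$, the functor $F\mapsto H^d(Y,F(L))$ is right exact by part (1). Divisibility follows by applying it to $F\xrightarrow{m}F\to F/m\to0$. ∎

**Corollary 4.4.** *Let $Y$ be a $d$-tube and $n\ge2$. Let $\mathcal X$ be a pointed, $(n-1)$-connected sheaf of spaces on $V$ whose homotopy sheaves are twists of coefficient sheaves. Then the natural map*
$$o:\pi_0\mathcal X(Y)\longrightarrow\pi_0(\tau_{\le n}\mathcal X)(Y)=H^n(Y,\pi_n\mathcal X)$$
*is surjective if $n\ge d-1$, and bijective if $n\ge d$.*

*Proof.* Only the stages $\le\dim V$ of the Postnikov tower matter, however much $V$ is shrunk. At a stage $i>n$, the obstruction to lifting a section lies in $H^{i+1}(Y,\pi_i\mathcal X)$, and two lifts differ by an element of $H^i(Y,\pi_i\mathcal X)$. Apply Theorem 4.1(1). ∎

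## 5. Divisibility and zero cycles

In this section we complete the proof of Theorem 1.2.

**Theorem 5.1.** *Let $d\ge3$ and let $Y$ be a $d$-tube with core $X$.*

1. *$H^{d-1}(Y,K_d^{MW}(L))$ is divisible for every line bundle $L$.*
2. *$\mathrm{CH}^d(Y)$ is uniquely divisible, and $\mathrm{CH}^d(Y)\cong\mathrm{Fil}^d\mathrm K_0(Y)\cong\mathrm{Fil}^d\mathrm K_0(X)$.*

We reduce part (1) to surfaces for primes invertible in $k$, and to threefolds for the characteristic.

### 5.1. Surfaces, away from the characteristic

**Proposition 5.2.** *If $Y$ is a $2$-tube and the prime $\ell$ is invertible in $k$, then $H^1(Y,K_2^{MW}(L))$ is $\ell$-divisible.*

*Proof.* Fix an isomorphism $\mu_\ell\cong\mathbb Z/\ell$. By the norm residue theorem [Vo], the Leray spectral sequence from the étale to the Nisnevich topology reads
$$E_2^{ij}=H^i(Y,K_j^M/\ell)\Longrightarrow H^{i+j}_{\text{ét}}(Y,\mathbb Z/\ell).$$
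It is supported in the columns $0\le i\le2$ by Theorem 4.1(1), so $E_2^{1j}=E_\infty^{1j}$. By (T3) and Artin vanishing, the abutment is zero in degrees $>2$. Hence $E_2^{1j}=0$ for $j\ge2$. Now apply Lemma 3.2 and Theorem 4.1(2). ∎

### 5.2. Threefolds, at the characteristic

**Proposition 5.3.** *If $k$ has characteristic $p>0$ and $Y$ is a $3$-tube, then $H^2(Y,K_3^{MW}(L))$ is $p$-divisible.*

*Proof.* By Lemma 3.2 and Theorem 4.1(2), it suffices to show that $H^2(Y,K_j^M/p)=0$ for $j\ge3$.

For every $j\ge0$, the Bloch–Kato–Gabber theorem [BK] gives an exact sequence of sheaves on $Y$
$$0\to K_j^M/p\to\Omega^j\xrightarrow{C^{-1}-1}\Omega^j/d\Omega^{j-1}\to\tilde\nu(j)\to0.$$
The two middle terms are quasi-coherent (the second via Frobenius), so they have no higher cohomology. Therefore $H^0(Y,\tilde\nu(j))$ surjects onto $H^2(Y,K_j^M/p)$. Moreover, for $i\ge1$,
$$H^i(Y,\tilde\nu(j))\cong H^{i+2}(Y,K_j^M/p)=0$$
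by Theorem 4.1.

In view of Theorem 3.5(1), the descent spectral sequence for $\mathrm K^{\inf}(Y)/p$ thus has a single column. For $j\ge3$ we obtain, using Theorem 3.5(2),
$$H^0(Y,\tilde\nu(j))\cong\pi_{j-2}(\mathrm K^{\inf}(Y)/p)\cong\pi_{j-2}(\mathrm K^{\inf}(X)/p).$$

We compute the last group by Nisnevich descent on $X$. For $n\ge1$, Theorem 3.5 identifies the stalk of $\pi_n(\mathrm K^{\inf}/p)$ at a point $x$ with $\tilde\nu(n+2)(k(x))$. This is zero by Lemma 3.7, since $\dim X\le3$. Hence $\mathrm K^{\inf}(X)/p$ has no homotopy in degrees $\ge1$, and the proposition follows. ∎

### 5.3. Proof of Theorem 5.1

*Proof of Theorem 5.1(1).* Fix a prime $\ell$. Put $n=2$ if $\ell$ is invertible in $k$, and $n=3$ otherwise. Let $E=L\oplus\mathcal O^{d-1}$, and point $\mathcal S_E$ by the section $e=(0,\dots,0,1)$. By Corollary 4.4, any class in $H^{d-1}(Y,K_d^{MW}(L))$ has the form $o(s)$. After shrinking $V$, we may take $s=(s_1,\dots,s_d)$ to be a nowhere vanishing section of $E$.

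Consider the block $s'=(s_2,\dots,s_{d-n+1})$, which does not include $s_d$. Let $J$ be the ideal cut out by the other coordinates. Adding $\gamma\in J^{\oplus(d-n)}$ to $s'$ does not change the class of $s$, since adding $t\gamma$ gives a homotopy through nowhere vanishing sections. The zero scheme $V'$ of $s'$ is disjoint from the zero locus of $J$. So by Lemma 2.1 we may assume that $V'$ is smooth of codimension $d-n$, and that $\dim(V'\cap X)\le n$. Its normal bundle is trivialised by $s'$.

On $V\setminus V'$, the homotopy $(1-t)s+te$ vanishes nowhere. Hence $o(s)$ is supported on $V'$. By (H2), it comes from $H^{n-1}(Y',K_n^{MW}(L))$, where $Y'=V'\times_VY$ is an $n$-tube. This group is $\ell$-divisible by Proposition 5.2 or 5.3. ∎

*Proof of Theorem 5.1(2).* **Step 1.** We show that, for $j=d$, the third terms of the fibre sequences in Theorem 3.6(3) vanish on $X$. Let $\mathcal H$ be the cdh sheafification of $\tilde\nu(d)$, or of $H^r_{\text{ét}}(-,\mu_\ell^{\otimes d})$ with $r>d$. These presheaves vanish on the henselian local rings of varieties of dimension $\le d$. Indeed, rigidity reduces this to residue fields, which have cohomological dimension $\le d$ and satisfy Lemma 3.7.

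We prove that $H^i_{\rm cdh}(T,\mathcal H)=0$ for all varieties $T$ of dimension $\le d$, by induction on $i$ and then on $\dim T$. We may take $T$ reduced. Any cdh cover of $T$ is refined by a Nisnevich cover after pullback along a suitable proper birational map $T'\to T$ [SV, Prop. 5.9]. So a given class vanishes Nisnevich locally on some $T'$; for $i=0$ this uses the previous paragraph. By the induction on $i$, it vanishes on $T'$. In the exact sequence of the abstract blow-up $T'\to T$, the centre and its preimage have smaller dimension. So the class is zero on $T$.

**Step 2.** Since $X$ is affine, Step 1 shows that $\mathbb Z(d)^{\rm mot}(X)/\ell$ lies in degrees $\le d+1$ for every prime $\ell$, including the characteristic. As $d+1<2d-1$, the group $H^{2d}_{\rm mot}(X,\mathbb Z(d))$ is torsion-free. Differentials into this group vanish rationally, hence vanish. Theorem 3.6(2) shows that there are no differentials out of it, and that $\mathrm{Fil}^{d+1}\mathrm K_0(X)=0$. So $\mathrm{Fil}^d\mathrm K_0(X)$ is torsion-free.

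**Step 3.** By Theorem 4.1, the group $\mathrm{CH}^j(Y)=H^j(Y,K_j^M)$ is zero for $j>d$ and divisible for $j=d$. We therefore have a surjection $\mathrm{CH}^d(Y)\to\mathrm{Fil}^d\mathrm K_0(Y)$. Its kernel is killed by $(d-1)!$, by Riemann–Roch without denominators [Fu2, §15.3]. By (T1), its target embeds in $\mathrm{Fil}^d\mathrm K_0(X)$.

The torsion subgroup of $\mathrm{CH}^d(Y)$ is thus both divisible and killed by $(d-1)!$, so it is zero. Finally, $\mathrm{CH}^d(Y)\to\mathrm{Fil}^d\mathrm K_0(X)$ is a rational isomorphism by Theorem 3.6(1). It goes from a uniquely divisible group to a torsion-free one, so it is an isomorphism. ∎

## 6. Cancellation and splitting

We now prove Theorem 1.1. The case $d=2$ concerns line bundles and is clear, so assume that $d\ge3$. Embed $X=\operatorname{Spec}A$ in an affine space and let $Y$ be the resulting $d$-tube. By (T1) we identify projective $A$-modules with bundles on $Y$. Put $L=\det P$.

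### 6.1. Suslin's conjecture

*Proof of Theorem 1.1(1).* Let $Q$ be stably isomorphic to $P$. Modules of rank $\ge d$ are cancellative [Su1], so $Q\oplus\mathcal O\cong E:=P\oplus\mathcal O$. Write $\mathcal S=\mathcal S_E$ and $\mathcal G=\mathcal G_E$. The bundle $P$ defines a base point $e$ of $\mathcal S$, and $Q$ defines an element $s\in\pi_0\mathcal S(Y)$. By Theorem 3.3, it suffices to show that $s$ lies in the orbit of $e$ under $\pi_0\mathcal G(Y)$. The orbit map $\mathcal G\to\mathcal S$, $g\mapsto ge$, induces on homotopy sheaves the twist of $q$ by $L$.

**Step 1.** Take $\sigma$ as in Lemma 3.4(3), with $q\sigma=m\ne0$. By Theorem 5.1(1) we may write
$$o(s)=m\beta=q_*\sigma_*\beta\quad\text{in }H^{d-1}(Y,K_d^{MW}(L)).$$
By Corollary 4.4, the class $\sigma_*\beta$ lifts to a section $g$ of the connective cover $\tau_{\ge d-1}\mathcal G$. Then $ge$ and $s$ have the same image in $\pi_0(\tau_{\le d-1}\mathcal S)(Y)$. The group $\pi_0\mathcal G(Y)$ also acts on this set. So, replacing $s$ by $g^{-1}s$, we may assume that $o(s)=0$.

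**Step 2.** Now $s$ lifts to $\tau_{\ge d}\mathcal S$. By Corollary 4.4, the map $\pi_0(\tau_{\ge d}\mathcal G)(Y)\to\pi_0(\tau_{\ge d}\mathcal S)(Y)$ identifies with
$$q_*:H^d(Y,\pi_d(\mathrm{GL}_d)(L))\longrightarrow H^d(Y,\pi_d(S_d)(L)).$$
The underlying map of sheaves has torsion cokernel by Lemma 3.4(1). By Theorem 4.1, the functor $H^d$ is right exact and kills torsion coefficient sheaves. Hence $q_*$ is surjective, and $s$ lies in the orbit of $e$. ∎

### 6.2. Murthy's conjecture

We first compare Euler classes with Chern classes.

**Lemma 6.1.** *The map $H^{d-1}(Y,K_{d-1}^{MW}(L))\to H^{d-1}(Y,K^M_{d-1})=\mathrm{CH}^{d-1}(Y)$ is injective.*

*Proof.* Write $K=K_d^{MW}$, and omit $Y$ and the twist by $L$ from the notation. The kernel of $K^{MW}_{d-1}\to K^M_{d-1}$ is $\eta K$, which is a quotient of $K/2$. Since $H^d$ kills torsion coefficient sheaves, it suffices to show that $H^{d-1}(K/2)=0$.

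The surjections $K\to K_d^M$ and $K\xrightarrow{2}2K$ have torsion kernels, so by Theorem 4.1 they induce isomorphisms on $H^d$. The long exact sequence of $2K\to K\to K/2$ therefore reads
$$H^{d-1}(K)\to H^{d-1}(K/2)\to\mathrm{CH}^d(Y)\xrightarrow{2}\mathrm{CH}^d(Y).$$
By Theorem 5.1, the first arrow is zero and the last is injective. ∎

*Proof of Theorem 1.1(2).* If $P\cong P'\oplus A$, extend $P'$ to a smooth affine neighbourhood of $X$ and take $\mathcal P=P'\oplus\mathcal O$.

Conversely, suppose that $P$ is pulled back from $\mathcal P$ along a map $X\to U$. Extending this map to $Y$ by (T2) shows that $c_{d-1}(P)=0$ in $\mathrm{CH}^{d-1}(Y)$. We must show that $\mathcal S_P(Y)$ is non-empty. The successive obstructions lie in the groups
$$H^{i+1}(Y,\pi_i(S_{d-1})(L)),\qquad i\ge d-2.$$

*The case $i=d-2$.* The obstruction is the Euler class in $H^{d-1}(Y,K_{d-1}^{MW}(L))$. Its image in the Chow group is an integer multiple of $c_{d-1}(P)$. By naturality it suffices to check this for the tautological bundle on a Grassmannian. There the class vanishes after pullback to the complement of the zero section, and the kernel of this pullback on $\mathrm{CH}^{d-1}$ is generated by $c_{d-1}$. So the Euler class of $P$ vanishes by Lemma 6.1.

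*The case $i=d-1$.* Let $F=\pi_{d-1}(S_{d-1})$, and let $T\subseteq F$ be its torsion subsheaf. Then $H^d(Y,T(L))=0$ by Theorem 4.1(2). The sheaf $(F/T)_{-d}$ is torsion-free, and it is torsion by Lemma 3.4(2), so it is zero. Hence $H^d(Y,(F/T)(L))=0$ by (H3), and so $H^d(Y,F(L))=0$.

*The case $i\ge d$.* The groups vanish by Theorem 4.1(1). ∎

### 6.3. Bundles of rank two on threefolds

Chern classes in $H^{2j}_{\rm mot}(-,\mathbb Z(j))$ are defined by the projective bundle formula. They are natural, and on smooth varieties they are the usual ones.

*Proof of Theorem 1.1(3).* Let $P$ and $Q$ have rank two, the same determinant, and the same class $c_2$ in $H^4_{\rm mot}(X,\mathbb Z(2))$. The element $x=[P]-[Q]$ lies in $\mathrm{Fil}^2\mathrm K_0(Y)$. Modulo $\mathrm{Fil}^3$, it is represented by $c_2(Q)-c_2(P)\in\mathrm{CH}^2(Y)$.

By naturality of the spectral sequence, $x$ maps into $\mathrm{Fil}^3\mathrm K_0(X)$. Theorem 5.1(2) then shows that $x\in\mathrm{Fil}^3\mathrm K_0(Y)=\mathrm{CH}^3(Y)$. In particular $c_2(P)=c_2(Q)$ on $Y$. So the total Chern classes of $P$ and $Q$ agree, and $c_3(x)=0$.

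On $\mathrm{CH}^3(Y)$ the map $c_3$ is multiplication by $2$, which is injective by Theorem 5.1(2). Thus $x=0$, so $P$ and $Q$ are stably isomorphic. They are isomorphic by Theorem 1.1(1). ∎
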